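\documentclass[11pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\ts}{\mathsf{t}}
\newcommand{\xx}{\mathsf{x}}
\newcommand{\yy}{\mathsf{y}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Steklov quantum ergodicity on polyhedra]{Branching holonomy and quantum ergodicity of Steklov eigenfunctions on convex polyhedra}
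\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost every convex polyhedron in $\R^3$ is quantum ergodic for the Steklov problem. The sufficient condition is explicit, and it holds for every tetrahedron with algebraically independent edge lengths. We also prove that almost all Steklov eigenfunctions of the regular tetrahedron are uniformly distributed on its boundary. A face wave splits at each edge, and its branches can meet again and interfere. The high-frequency dynamics is therefore an automorphism group of a finite von Neumann algebra. The main analytic step is a rigidity theorem, valid on every convex polyhedron: each fixed element of this group commutes with all holonomies of the edge scattering matrices. It follows from an angular flux estimate, applied at two levels with different vertex cutoffs. The holonomy is then determined by an explicit dihedral scattering formula and plane geometry. No dynamical hypothesis is made.
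\end{abstract}

\maketitle

\section{The problem and the results}

Let $\Omega\subset\R^3$ be a bounded convex polyhedron and $\Lambda$ its Dirichlet-to-Neumann operator. We fix an arbitrary orthonormal basis $(u_j)$ of $L^2(\partial\Omega)$ with $\Lambda u_j=\sigma_ju_j$ and $\sigma_0\le\sigma_1\le\cdots$. The harmonic extensions solve
\begin{equation}
\Delta u_j=0\quad\text{in }\Omega,\qquad \partial_\nu u_j=\sigma_ju_j\quad\text{on }\partial\Omega .
\end{equation}
The eigenvalues obey the Weyl law \cite{Ag,R}
\begin{equation}\label{eq:weyl}
N(L):=\#\{j:\sigma_j<L\}=\frac{|\partial\Omega|}{4\pi}L^2+o(L^2).
\end{equation}
The second term was found for cuboids by Girouard--Lagac\'e--Polterovich--Savo \cite{GLPS}, and for the regular tetrahedron by Park \cite{P}. Park shows that a face wave is reflected and transmitted at each edge. For counting eigenvalues it is enough to know where these branches can go. We study the distribution of the eigenfunctions, which depends on the amplitudes and phases of all branches over arbitrarily long times. Equidistribution can fail: each separated eigenfunction of a cuboid concentrates, at high frequency, on one pair of opposite faces or on a smaller set \cite{GLPS}.

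An \emph{observable} is a sum of classical pseudodifferential operators of order zero, each with kernel compactly supported in $F\times F$ for an open face $F$. Write $a$ for the principal symbol of an observable $A$, and $\mu$ for the Liouville probability measure on the unit cotangent bundle of the faces. We call $\Omega$ \emph{Steklov quantum ergodic} if, for every eigenbasis and every observable,
\begin{equation}\label{eq:QE}
\lim_{L\to\infty}\frac1{N(L)}\sum_{\sigma_j<L}\Big|\langle Au_j,u_j\rangle-\int a\,d\mu\Big|^2=0 .
\end{equation}

\subsection{Generic convex polyhedra}
A \emph{generalized diagonal} is a path on $\partial\Omega$ from a vertex to a vertex, with no vertex in between, which is straight in the faces. At each edge it either reflects specularly or continues straight into the unfolded adjacent face. The edges themselves also count as generalized diagonals. Consider the following conditions.
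\begin{enumerate}[label=(H\arabic*)]
\item No dihedral angle equals $\pi/m$ with $m$ an integer.
\item Every face angle is an irrational multiple of $\pi$.
\item For each edge $e$, the only generalized diagonal of length $|e|$ is $e$.
\end{enumerate}

\begin{theorem}[quantum ergodicity]\label{thm:QE}
A convex polyhedron satisfying \textup{(H1)--(H3)} is Steklov quantum ergodic. In particular, every eigenbasis has a subsequence of density one along which
\begin{equation}\label{eq:equi}
\int_{\partial\Omega}f|u_j|^2\,dS\longrightarrow\frac1{|\partial\Omega|}\int_{\partial\Omega}f\,dS\qquad\text{for all }f\in C(\partial\Omega).
\end{equation}
\end{theorem}

\begin{theorem}[genericity]\label{thm:generic}
In the manifold of convex polyhedra of any given combinatorial type, \textup{(H1)--(H3)} hold outside a countable union of hypersurfaces, and hence on a residual set of full measure. They hold for every tetrahedron whose six edge lengths are algebraically independent over $\mathbb Q$.
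\end{theorem}

As far as we know, these are the first convex domains in $\R^3$ shown to be Steklov quantum ergodic.

\subsection{The regular tetrahedron}
The regular tetrahedron violates (H2) and (H3), but the conclusion in position space survives.

\begin{theorem}[uniform boundary distribution]\label{thm:tetra}
Every Steklov eigenbasis of the regular tetrahedron satisfies \eqref{eq:equi} along a subsequence of density one.
\end{theorem}

\subsection{Rigidity of the branching dynamics}
Both equidistribution theorems rest on Theorem~\ref{thm:rigidity}, which holds for every convex polyhedron. It says that a conserved quantity of the branching dynamics commutes with the transport around every closed loop, although the waves themselves move only along straight lines. It is a matrix-valued counterpart of the main step in OpenAI's proof of ergodicity for irrational triangular billiards \cite{O}, from which we take two ideas. Section~\ref{subsec:relation} describes this debt and the relation to earlier work on ray splitting.

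Sections~\ref{sec:wedge}--\ref{sec:variance} bound the quantum variance by a time average in an operator algebra. Sections~\ref{sec:flux} and~\ref{sec:rigid} prove the rigidity theorem. The holonomy is computed in Sections~\ref{sec:generic} and~\ref{sec:tetra}, and the proofs are completed in Section~\ref{sec:final}. Constants implied by $\lesssim$ depend only on $\Omega$.

\section{The exact dihedral scattering matrix}\label{sec:wedge}

\subsection{Reflection and transmission coefficients}
Fix $0<\alpha<\pi$ and put $\gamma=\pi/\alpha$. For $\kappa\in\R$ define
\begin{equation}\label{eq:R}
\begin{gathered}
\delta(\kappa)=\int_0^\infty\frac{\sinh((\pi-\alpha)v)}{\cosh(\pi v)\sinh(\alpha v)}\,\frac{\sin(4\kappa v)}{v}\,dv,\\
R_-=-e^{-i\delta(\kappa)},\qquad R_+=R_-\,\frac{\cos\gamma(\pi/2-i\kappa)}{\cos\gamma(\pi/2+i\kappa)},\qquad
S(\kappa)=\begin{pmatrix}\rr&\ts\\ \ts&\rr\end{pmatrix},\quad \rr\pm\ts=R_\pm .
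\end{gathered}
\end{equation}
Note that $\delta'(0)/(4\pi)$ is the edge invariant $c_\alpha$ of \cite{P}.

\begin{lemma}\label{lem:S}
The matrix $S(\kappa)$ is unitary, and $S(-\kappa)=S(\kappa)^{-1}$. With $\tanh\kappa=\sin\theta$, it is a Lipschitz function of $\theta\in\R/2\pi\mathbb Z$. If $\gamma\notin\mathbb Z$, then $\rr\ts\ne0$ for $\kappa\ne0$, and
\begin{equation}\label{eq:ratio}
\ts/\rr=i\tan(\pi\gamma/2)\tanh(\gamma\kappa).
\end{equation}
\end{lemma}

\begin{proof}
Only the Lipschitz bound is not immediate from \eqref{eq:R}. The function $\delta'$ is the cosine transform, at $4\kappa$, of an even exponentially decreasing function holomorphic in $|\operatorname{Im}v|<1/2$. Hence $\delta'=O(e^{-|\kappa|})$. Also $(R_+/R_-)'=O(e^{-2\gamma|\kappa|})$, while $|d\kappa/d\theta|=\cosh\kappa$.
\end{proof}

\subsection{The scattering solution}
Use polar coordinates $\varrho>0$, $0<\vartheta<\alpha$ in the planar sector. Near each side, let $s$ be the distance along that side and $n$ the distance from it.

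\begin{lemma}\label{lem:wedge}
For $\kappa>0$ there is a function $U_\kappa$, locally in $H^1$ up to the corner, with $\Delta U_\kappa=U_\kappa$ in the sector and $\partial_\nu U_\kappa=(\cosh\kappa)U_\kappa$ on its sides. For $\varrho\ge1$ it is the sum of
\begin{equation}\label{eq:waves}
\big(e^{-is\sinh\kappa}+\rr e^{is\sinh\kappa}\big)e^{-n\cosh\kappa}\qquad\text{and}\qquad \ts e^{is\sinh\kappa}e^{-n\cosh\kappa},
\end{equation}
cut off to angular neighborhoods of the first and second side respectively, and a remainder which decreases exponentially with all its derivatives. These bounds persist under $\partial_\kappa$ and $\varrho\partial_\varrho$, locally uniformly in $\kappa$.
\end{lemma}

\begin{proof}
We follow the method of Malyuzhinets \cite{Ma}. For $-\pi/2<\operatorname{Re}z<\alpha+\pi/2$ put
\[
g(z)=\exp\int_0^\infty\frac{\big(\cosh(v(2z-\alpha))-1\big)\cos(2\kappa v)}{v\cosh(\pi v)\sinh(\alpha v)}\,dv .
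\]
Then $g(\alpha-z)=g(z)$. For $|\operatorname{Re}z|<\pi/2$,
\[
\log\frac{g(z+\alpha)}{g(z)}=2\int_0^\infty\frac{\sinh(2vz)\cos(2\kappa v)}{v\cosh(\pi v)}\,dv=\log\frac{\cosh\kappa+\sin z}{\cosh\kappa-\sin z},
\]
as one sees by differentiating in $z$. This continues $g$ meromorphically, with all poles on the lines $\operatorname{Im}z=\pm\kappa$. Put $g_-=g$ and $g_+(z)=g(z)\cos\gamma z$. Then
\begin{equation}\label{eq:functional}
(\cosh\kappa+\sin z)g_\pm(z)\ \text{is even},\qquad g_\pm(\alpha-z)=\mp g_\pm(z).
\end{equation}
Write $g'/g$ as a principal value integral over $v\in\R$ and shift the contour. The pole at $v=0$ gives $g'/g=\pm i\gamma+O(e^{-c|\operatorname{Im}z|})$ as $\operatorname{Im}z\to\pm\infty$. Thus $g_+$ and $g_-$ tend exponentially to constants at both ends of every vertical strip.

Let $\mathcal C$ run from $\pi+i\infty$ to $-\pi+i\infty$ above the poles, and set
\[
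U_\pm(\varrho,\vartheta)=\int_{\mathcal C}e^{\varrho\cos z}\big(g_\pm(\vartheta+z)-g_\pm(\vartheta-z)\big)\,dz .
\]
These functions solve $\Delta U=U$. By \eqref{eq:functional}, $U_+$ is even and $U_-$ is odd about the bisector. Integration by parts and \eqref{eq:functional} give $(\varrho^{-1}\partial_\vartheta+\cosh\kappa)U_\pm=0$ at $\vartheta=0$. The limiting constants of $g_\pm$ contribute a multiple of the Bessel function $I_0(\varrho)$. The rest is bounded near the corner, with gradient $O(\varrho^{c-1})$ for some $c>0$.

Now regard $U_\pm$ as the integral of $e^{\varrho\cos z}g_\pm(\vartheta+z)$ over $\mathcal C\cup(-\mathcal C)$. Deform this contour to the lines $\operatorname{Re}z=\pm(\pi/2+c')$, where $0<c'<\alpha/2$ is chosen locally in $\vartheta$ to avoid the poles. The line integrals decrease exponentially in $\varrho$. The only poles which can be crossed are $\vartheta+z=-\pi/2\pm i\kappa$, for $\vartheta<c'$, and their mirror images. These give the waves $e^{\pm is\sinh\kappa-n\cosh\kappa}$. By \eqref{eq:functional}, the ratio of the outgoing to the incoming residue is
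\[
-g_\pm(\pi/2-i\kappa)/g_\pm(\pi/2+i\kappa)=R_\pm ,
\]
since $\arg g(\pi/2+i\kappa)=\delta(\kappa)/2$. Normalize the incoming amplitudes on the first side to be one, and take $U_\kappa=(U_++U_-)/2$. All the estimates may be differentiated under the integral sign.
\end{proof}

\section{Branching transport and its operator algebra}\label{sec:algebra}

\subsection{Tiles, hinges and transport}
A \emph{tile} is a face of $\Omega$ together with an isometric embedding of it into $\R^2$. We use the same letter for a tile and its image polygon. A side of a tile belongs to a \emph{hinge} of four tiles: the tile itself, its mirror image in that side, and the two placements of the adjacent face along the same side. Two of the four lie on each side of the hinge. Let $\Tcal$ be the countable set of tiles generated from one tile by completing hinges. Let $\Gamma$ be the group of orientation-preserving isometries of $\R^2$ which preserve $\Tcal$. It acts freely on $\Tcal$, with two orbits for each face. For $x$ on no side of a tile, put
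\[
\Hcal_x=\ell^2(\{P\in\Tcal:x\in P\}),
\]
with standard basis $(\ee_P)$.

A polygonal path is \emph{regular} if it avoids all vertices of tiles, and its corners and endpoints lie on no side. Fix a direction $v=(\cos\theta,\sin\theta)$. We transport vectors along a regular path as follows. The amplitude on a tile is constant while the path stays in that tile. When the path crosses a hinge toward the unit normal $n$, the two amplitudes behind the hinge determine the two ahead of it through
\begin{equation}\label{eq:hinge}
\xi_+=S(\kappa)\xi_-,\qquad \tanh\kappa=v\cdot n .
\end{equation}
Here $S$ belongs to the dihedral angle of the edge, and $\rr$ connects mirror images. The matrix depends on $v$, not on the direction of the path. Near a vertex a segment sweeps a polar angle less than $\pi$, so along a segment each branch crosses boundedly many hinges per unit length. Transport is therefore a unitary matrix with finite rows and columns. Transport around a loop is called its \emph{holonomy}.

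Choose $r_0>0$ so that in each face the disc of radius $3r_0$ about a vertex meets only the two sides at that vertex. Let $d(P,x)$ be the minimum of $r_0$ and the distance from $x$ to the vertices of $P$. It is $1$-Lipschitz along branches. We regard $d$ as a diagonal operator and put $E_\eps=\one_{\{d>\eps\}}$.

Transport is flat away from the vertices. Precisely, there is $c_0\in(0,1/8)$ such that a tile with $d(P,x)>\eps/2$ meets at most one hinge within distance $4c_0\eps$ of $x$. Within that disc the transport of $\ee_P$ depends only on the endpoint. This gives local \emph{parallel frames}, Lipschitz in $\theta$, in which transport is the identity. It also shows that the transport of a given $\ee_P$ along a regular path is unchanged by a uniformly small regular perturbation with the same endpoints.

\subsection{The algebra and its two flows}
Let $\Mcal$ be the von Neumann algebra of bounded measurable $\Gamma$-equivariant fields $w(x,v)\in B(\Hcal_x)$. Put
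\begin{equation}
\tau(w)=\frac1{4\pi|\partial\Omega|}\sum_{P\in\Tcal/\Gamma}\int_P\int_0^{2\pi}w(x,v)_{PP}\,d\theta\,dx .
\end{equation}
A sum over $\Gamma$-orbits of tuples of tiles can be computed with any one member of the tuple held in a fundamental domain. Hence $\tau$ is a faithful normal tracial state. We write $\|w\|$ for the operator norm, and $\|w\|_2=\tau(w^*w)^{1/2}$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2(\Mcal)$. A symbol $a$ defines a diagonal element of $\Mcal$, with $\tau(a)=\int a\,d\mu$.

Define
\begin{equation}
(X_tw)(x,v)=T^{-1}w(x+tv,v)T,
\end{equation}
where $T$ is transport along the segment from $x$ to $x+tv$. Define $Y_s$ in the same way with the segment from $x$ to $x+sv^\perp$. The same regrouping shows that these are trace-preserving automorphism groups. Their generators $X,Y$ are skew-adjoint in $L^2(\Mcal)$ and obey the Leibniz rule on bounded elements. In a parallel frame they are $v\cdot\nabla$ and $v^\perp\cdot\nabla$. Flatness gives
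\begin{equation}\label{eq:commute}
X_tY_sw=Y_sX_tw\qquad\text{if }w=E_\eps wE_\eps,\quad |s|,|t|\le c_0\eps .
\end{equation}
The algebra of conserved quantities is
\[
\Ncal=\{K\in\Mcal:X_tK=K\text{ for all }t\}.
\]
By the mean ergodic theorem, $a_T=T^{-1}\int_0^TX_ta\,dt$ converges in $L^2(\Mcal)$ to the orthogonal projection $K_a$ of $a$ onto $\ker X$. The averages are bounded, so $K_a\in\Ncal$.

\section{Wave packets and the quantum variance}\label{sec:variance}

\subsection{Propagation of a packet}
Fix $\phi$ with $\widehat\phi\in C_c^\infty(\R^2)$ and $\|\phi\|_{L^2}=1$. For $x_0\in\R^2$ and $\eta_0=|\eta_0|v\ne0$ put
\[
f(x)=h^{-1/2}\phi\big(h^{-1/2}(x-x_0)\big)e^{i\eta_0\cdot(x-x_0)/h},\qquad f_t=e^{-it\sqrt{-\Delta}}f .
\]
Let $f_t^P\in L^2(\partial\Omega)$ be the restriction of $f_t$ to the tile $P$, pulled back to its face.

\begin{lemma}\label{lem:packet}
Suppose that $v$ is neither parallel nor perpendicular to a side, that the segment from $x_0\in P$ to $x_0+tv$ is regular, and that $t>0$. If $T$ is its transport, then
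\begin{equation}\label{eq:packet}
e^{-it\Lambda}f^P=\sum_QT_{QP}f_t^Q+o(1)\qquad\text{in }L^2(\partial\Omega),\quad h\to0 .
\end{equation}
\end{lemma}

\begin{proof}
There are finitely many branches. By linearity and unitarity it suffices to treat one branch during a time interval in which it either stays in an open face, or crosses one edge inside a small ball where $\Omega$ coincides with a dihedral wedge.

Write $f_t$ as a superposition of the waves $e^{i\eta\cdot x-it|\eta|}$. In the first case replace $e^{i\eta\cdot x}$ by its decaying harmonic extension to the half-space. In the second, let $z$ be the coordinate along the edge and $Z$ the transverse variable, with the origin on the edge. Replace $e^{i\eta\cdot x}$ by $e^{i\eta_zz}U_\kappa(|\eta_z|Z)$, where $\tanh\kappa=\eta\cdot n/|\eta|$. Since $|\eta_z|\cosh\kappa=|\eta|$, in both cases we obtain a harmonic function $W(t)$ with $\partial_\nu W=i\partial_tW$.

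On the support of $\widehat f$, the parameter $\kappa$ stays in a compact subset of $(0,\infty)$. By Lemma~\ref{lem:wedge} and integration by parts in $\eta$, the functions $W$ and $\partial_tW$ are locally $O(h^\infty)$ in $H^1$ away from the incoming and outgoing ray segments. Take a fixed cutoff $\zeta$, equal to one near these segments and supported where $\Omega$ agrees with the model. Then $\Delta(\zeta W)$ and $(\partial_\nu-i\partial_t)(\zeta W)$ are $O(h^\infty)$ in $L^2(\Omega)$ and $L^2(\partial\Omega)$ respectively.

Harmonic extension is bounded from $L^2(\partial\Omega)$ to $L^2(\Omega)$, by duality with Dirichlet $H^2$ regularity on convex domains \cite[Theorem~3.2.1.2]{G}. Green's formula against harmonic extensions therefore shows that the trace of $\zeta W$ lies in $\dom\Lambda$, and that $(\Lambda-i\partial_t)(\zeta W)=O(h^\infty)$. Apply Duhamel's formula. At the two end times, \eqref{eq:waves} identifies the trace with the incoming packet and with the outgoing packets of amplitudes $\rr,\ts$. The error from freezing $\kappa$ at $\eta_0/h$ is $O(h^{1/2})$.
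\end{proof}

\subsection{Reduction to the time average}
\begin{proposition}\label{prop:variance}
For every convex polyhedron and every self-adjoint observable,
\begin{equation}\label{eq:variance}
\limsup_{L\to\infty}\frac1{N(L)}\sum_{\sigma_j<L}|\langle Au_j,u_j\rangle-\tau(a)|^2\le2\|K_a-\tau(a)\|_2^2 .
\end{equation}
\end{proposition}

\begin{proof}
Put $B=T^{-1}\int_0^Te^{it\Lambda}Ae^{-it\Lambda}dt-\tau(a)$, $h=1/L$ and $\Pi=\one_{[0,L)}(\Lambda)$. The sum in \eqref{eq:variance} is at most $\Tr(\Pi B^2)$.

An observable multiplies a packet by the value of its symbol, up to $o(1)$. The relation \eqref{eq:packet} can be inverted because transport is unitary with finite rows. Dominated convergence in $t$ gives, for almost every $(x_0,\eta_0)$ with $x_0\in P$,
\[
Bf^P=\sum_Q\big(a_T-\tau(a)\big)(x_0,v)_{QP}\,f^Q+o(1),
\]
where the sum is finite. Two different tiles pull $(x_0,v)$ back to the same phase point only if they are mirror images in the line $x_0+\R v$. This happens for countably many lines. Thus, almost everywhere, the $f^Q$ are asymptotically orthonormal and $\|Bf^P\|^2\to\big((a_T-\tau(a))^2\big)_{PP}$.

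Choose one tile $P$ for each face and put
\[
\Pi'=(2\pi h)^{-2}\sum_P\int_P\int_{|\eta_0|<1}|f^P\rangle\langle f^P|\,d\eta_0\,dx_0 .
\]
The resolution of the identity by packets gives $0\le\Pi'\le1$. The half-space construction in Lemma~\ref{lem:packet} shows that $f^P$ is within $o(1)$ of a quasimode of $h\Lambda$ at energy $|\eta_0|$. Hence $\|\Pi f^P\|\to1$ almost everywhere in the range of integration. With \eqref{eq:weyl}, this shows that $\Tr\Pi$, $\Tr\Pi'$ and $\Tr(\Pi\Pi')$ all equal $(1+o(1))N(L)$. Apply the Cauchy--Schwarz inequality to the two terms of $\Pi-\Pi'=\Pi(1-\Pi')-(1-\Pi)\Pi'$. The trace norm of $\Pi-\Pi'$ is then $o(N(L))$. Therefore
\[
\Tr(\Pi B^2)=\Tr(\Pi'B^2)+o(N(L))\le\big(2\|a_T-\tau(a)\|_2^2+o(1)\big)N(L),
\]
again by dominated convergence. Let $T\to\infty$.
\end{proof}

\section{Angular flux estimates}\label{sec:flux}

On a flat surface, $[\partial_\theta,X]=Y$. Here $\partial_\theta$ does not respect the hinge relation, because $S$ depends on $\theta$. We correct it by a connection, whose curvature is necessarily singular at the vertices.

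\subsection{A connection in the direction variable}
Call a field $\chi$ of skew-adjoint operators \emph{compatible} if across every hinge
\begin{equation}\label{eq:compatible}
\chi_+=S\chi_-S^{-1}-(\partial_\theta S)S^{-1}.
\end{equation}
This says that $\partial_\theta+\chi$ preserves \eqref{eq:hinge}. In a parallel frame $\partial_\theta+\chi$ becomes $\partial_\theta+\widetilde\chi$, where $\widetilde\chi$ has no jumps in $x$. We write $X\chi$ and $Y\chi$ for $v\cdot\nabla\widetilde\chi$ and $v^\perp\cdot\nabla\widetilde\chi$, which do not depend on the frame.

\begin{lemma}\label{lem:gauge}
For each $J\ge2$ there is a compatible $\chi\in\Mcal$ with $\|\chi\|\lesssim1$, which is locally Lipschitz in $x$ in parallel frames. It connects only tiles with the same value of $d$, and with the same nearest vertex if $d<r_0$. For $\eps\le1/2$,
\begin{equation}\label{eq:curvature}
\|E_\eps X\chi\|_2^2\lesssim1+J^{-1}\log(1/\eps),\qquad \|E_\eps Y\chi\|_2^2\lesssim J\log(1/\eps).
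\end{equation}
\end{lemma}

\begin{proof}
Condition \eqref{eq:compatible} is affine, so solutions can be patched by partitions of unity. Where $d>r_0/4$, take $\chi_\pm=\mp\frac12(\partial_\theta S)S^{-1}$, cut off to a thin collar of each hinge. This is compatible because $S$ commutes with $\partial_\theta S$.

Near a point $p$, consider the tiles with a vertex at $p$. Let $V$ be their transport along an arc about $p$, starting on the ray $p-\R_+v$. Take $\chi=-(\partial_\theta V)V^{-1}$, with the starting ray held fixed in the differentiation. This field is compatible, and it is constant in parallel frames. On an arc shorter than the least face angle, transport is a direct sum of blocks $1$ and $S$. So $V$ is a product of boundedly many such factors, and $\chi$ is bounded by Lemma~\ref{lem:S}.

The clockwise and counterclockwise arcs give two values of $\chi$ near the ray $p+\R_+v$. Interpolate between them by a function of the polar angle, in the sector of opening $1/J$ about this ray. In the sector, the polar angle has derivative $O(1/(Jd))$ along $v$ and $O(1/d)$ along $v^\perp$. Hence $X\chi=O(1/d)$ and $Y\chi=O(J/d)$ there. Patch the two constructions by a function of $d$ in $r_0/4<d<r_0/2$. Outside the sectors both derivatives are $O(1)$. Integration in polar coordinates gives \eqref{eq:curvature}.
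\end{proof}

Put $D=\partial_\theta+[\chi,\,\cdot\,]$. It generates the trace-preserving automorphisms
\[
(\Theta_\varphi w)(x,\theta)=u_\varphi\,w(x,\theta+\varphi)\,u_\varphi^*,\qquad \partial_\varphi u_\varphi=u_\varphi\,\chi(x,\theta+\varphi),\quad u_0=1,
\]
which fix $E_\eps$. For real $\ell$ with $|\ell|\ge2$ define
\[
G_\ell=(\ell-D)^{-1},\qquad m_\ell=\big((\ell-D)^2+1\big)^{-1},\qquad k_\ell=(\ell-D)m_\ell .
\]
The operator $\ell G_\ell$ is an average of the $\Theta_\varphi$, so it is a contraction in both $\|\cdot\|$ and $\|\cdot\|_2$.

Call $w\in\Mcal$ \emph{$\eps$-admissible} if $w=w^*=E_\eps wE_\eps$, $\|w\|\le1$, and $w\in\dom X\cap\dom Y$. For two such elements, taking difference quotients in \eqref{eq:commute} gives
\begin{equation}\label{eq:flat}
\langle Xw,Yw'\rangle=\langle Yw,Xw'\rangle .
\end{equation}

\begin{lemma}\label{lem:resolvent}
If $w$ is $\eps$-admissible, then so is $\ell G_\ell w$, and
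\begin{equation}\label{eq:resolvent}
XG_\ell w=k_\ell\widetilde\xx-m_\ell\widetilde\yy,\qquad YG_\ell w=k_\ell\widetilde\yy+m_\ell\widetilde\xx,
\end{equation}
where $\widetilde\xx=Xw+[X\chi,G_\ell w]$ and $\widetilde\yy=Yw+[Y\chi,G_\ell w]$.
\end{lemma}

\begin{proof}
In a parallel frame, $Z_\pm=X\pm iY$ is $e^{\mp i\theta}(\partial_1\pm i\partial_2)$. On $\{d>\eps\}$, the unitary $u_\varphi$ solves an equation whose coefficient is Lipschitz in $x$ in operator norm. Differentiate that equation in $x$, and apply the Leibniz rule to the three bounded factors of $\Theta_\varphi w$. This gives, in $L^2(\Mcal)$,
\[
Z_\pm\Theta_\varphi w=e^{\pm i\varphi}\Theta_\varphi Z_\pm w+\int_0^\varphi e^{\pm i\psi}\Theta_\psi\big[Z_\pm\chi,\Theta_{\varphi-\psi}w\big]\,d\psi .
\]
The Laplace transform of this identity is $Z_\pm G_\ell w=(\ell-D\mp i)^{-1}(\widetilde\xx\pm i\widetilde\yy)$. Finally, $(\ell-D\mp i)^{-1}=k_\ell\pm im_\ell$.
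\end{proof}

\subsection{The flux inequalities}
For $\yy\in L^2(\Mcal)$ and $L\ge2$ define
\begin{equation}
\Phi_L(\yy)=\sup_{\ell\ge L}\ \ell\,\|G_\ell\yy\|_2^2\le\|\yy\|_2^2/L .
\end{equation}
Roughly, this is the mass of $\yy$ per angular mode, averaged over $L$ or more modes.

\begin{proposition}\label{prop:flux}
Let $w$ be $\eps$-admissible, let $2\le L\le L'$, and put $b=\|E_\eps X\chi\|_2+L^{-1}\|E_\eps Y\chi\|_2$. Then
\begin{equation}\label{eq:fluxI}
\Phi_L(Yw)\lesssim\Phi_{L'}(Yw)+L'\|Xw\|_2^2+b^2/L .
\end{equation}
If also $Xw\in\dom Y$, then
\begin{equation}\label{eq:fluxII}
\Phi_L(Yw)\lesssim\|YXw\|_2+L\|Xw\|_2^2+b^2/L .
\end{equation}
\end{proposition}

\begin{proof}
Put $\xx=Xw$, $\yy=Yw$ and $\Phi=\Phi_L(\yy)$. All elements below are self-adjoint, so their scalar products are real. For $\ell\ge L$, apply \eqref{eq:flat} to $w$ and $G_\ell w$, and insert \eqref{eq:resolvent}:
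\begin{equation}\label{eq:identity}
\langle\yy,m_\ell\yy\rangle+\langle\xx,m_\ell\xx\rangle=\langle\yy,(k_\ell-k_\ell^*)\xx\rangle+\mathcal E(\ell).
\end{equation}
The error $\mathcal E$ consists of the four terms containing $X\chi$ or $Y\chi$. We have
\begin{gather*}
\|[X\chi,G_\ell w]\|_2\le2b/\ell,\qquad \|[Y\chi,G_\ell w]\|_2\le2bL/\ell,\\
\|k_\ell^*\yy\|_2+\ell\|m_\ell^*\yy\|_2\lesssim\|G_\ell\yy\|_2\le(\Phi/\ell)^{1/2}.
\end{gather*}
Consequently $|\mathcal E(\ell)|\lesssim b\Phi^{1/2}\ell^{-3/2}+bL\|\xx\|_2\ell^{-2}$.

Represent $D$ as multiplication by $i\lambda$. For $L\le L_1\le L'$, direct integration gives
\begin{gather*}
\int_{L_1}^\infty\operatorname{Re}m_\ell\,d\ell=\frac12\int_{-1}^1\frac{L_1\,ds}{L_1^2+(\lambda+s)^2}\asymp\frac{L_1}{L_1^2+\lambda^2},\\
\Big|\int_{L_1}^{L'}(k_\ell-k_\ell^*)\,d\ell\Big|\lesssim\frac{L'}{|L'-i\lambda|}.
\end{gather*}
Integrate \eqref{eq:identity} from $L_1$ to $L'$. By the first formula,
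\begin{equation}\label{eq:integrated}
L_1\|G_{L_1}\yy\|_2^2\lesssim\Phi_{L'}(\yy)+|I|+b(\Phi/L)^{1/2}+b\|\xx\|_2+\|\xx\|_2^2,
\end{equation}
where $I=\int_{L_1}^{L'}\langle\yy,(k_\ell-k_\ell^*)\xx\rangle\,d\ell$. By the second, $|I|\lesssim(L'\Phi_{L'}(\yy))^{1/2}\|\xx\|_2$. Take the supremum over $L_1$ and absorb the term containing $\Phi^{1/2}$. This proves \eqref{eq:fluxI}.

For \eqref{eq:fluxII} we estimate $I$ differently. We have $k_{-\ell}=-k_\ell^*$ and $G_{-\ell}=-G_\ell^*$. So \eqref{eq:resolvent}, used at $\pm\ell$, gives
\[
\big\|(k_\ell-k_\ell^*)\yy-Y(G_\ell-G_\ell^*)w\big\|_2\lesssim(bL+\|\xx\|_2)\ell^{-2}.
\]
The operator $\int_{L_1}^{L'}(G_\ell-G_\ell^*)\,d\ell$ has norm at most $\pi$. Moving $Y$ onto $\xx$ therefore yields $|I|\lesssim\|Y\xx\|_2+b\|\xx\|_2+\|\xx\|_2^2$. Let $L'\to\infty$ in \eqref{eq:integrated} and conclude as before.
\end{proof}

\section{Transverse rigidity of conserved quantities}\label{sec:rigid}

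\subsection{Cutting off near the vertices}
\begin{lemma}\label{lem:cutoff}
Let $K=K^*\in\Ncal$ with $\|K\|\le1$. Let $0<\eps\le\eta\le1$ and $2\eps<r_0$. There is an $(\eps/2)$-admissible $w_\eps$ such that
\begin{gather}
\|w_\eps-K\|_2\lesssim\eta^{1/2}+\sup_{|s|\le\eps}\|Y_sK-K\|_2,\label{eq:approx}\\
\|Y^jXw_\eps\|_2\lesssim\eps^{1-j}\eta^{-1/2},\qquad j=0,1,2.\label{eq:derivs}
\end{gather}
\end{lemma}

\begin{proof}
Consider the increasing family of projections $p_t=\bigvee_{|s|\le t}X_s(1-E_\eps)$. For $|s|\le\eps$ we have $X_s(1-E_\eps)\le1-E_{2\eps}$, and the latter has trace $O(\eps^2)$. The trace is subadditive on joins of projections, so $\tau(p_t)\lesssim\eps(\eps+t)$. Put
\[
T=\eta/\eps,\qquad q=1-\frac1T\int_0^Tp_t\,dt .
\]
Then $0\le q\le E_\eps$ and $\|1-q\|_2^2\lesssim\eta$. Since $X_sp_t\le p_{t+|s|}$, the difference $X_sq-q$ lies between $\pm(|s|/T)p_{T+2|s|}$. Hence $q\in\dom X$ and $\|Xq\|_2\lesssim\eta^{1/2}/T=\eps\eta^{-1/2}$. As $XK=0$, the same bound holds for $X(qKq)$.

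Let $\zeta$ be a fixed smooth probability density supported in $[-c_0,c_0]$, and put
\[
w_\eps=\int\zeta(s)\,Y_{\eps s}(qKq)\,ds .
\]
By \eqref{eq:commute}, $X$ passes under the integral. Each derivative $Y$ falls on $\zeta$ and costs $O(1/\eps)$.
\end{proof}

\subsection{The transverse derivative}
A cutoff across many scales makes $\|YXw\|_2$ small, but it makes the curvature term $b$ large. We therefore use it only at a high angular level. A second cutoff, across fewer scales, carries the estimate down to the level $J$ of the connection.

\begin{proposition}\label{prop:YK}
Every $K\in\Ncal$ belongs to $\dom Y$, and $\|YK\|_2\lesssim\|K\|$.
\end{proposition}

\begin{proof}
We may assume $K=K^*$ and $\|K\|\le1$. Let $J$ be a large integer, use the connection of Lemma~\ref{lem:gauge} with this $J$, and put $M=J^3$.

\emph{The high level.} Apply Lemma~\ref{lem:cutoff} with $\eta=1/J$, and set
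\[
w'=\frac1M\sum_{n=M+1}^{2M}w_{2^{-n}} .
\]
This element is $2^{-2M-1}$-admissible, and $\|Xw'\|_2^2\lesssim J4^{-M}$. By \eqref{eq:approx}, $w'\to K$ in $L^2(\Mcal)$ as $J\to\infty$. For $n\le n'$, \eqref{eq:derivs} gives
\[
|\langle YXw_{2^{-n}},YXw_{2^{-n'}}\rangle|\le\|Y^2Xw_{2^{-n}}\|_2\|Xw_{2^{-n'}}\|_2\lesssim J2^{n-n'} .
\]
Hence $\|YXw'\|_2^2\lesssim J/M=J^{-2}$. At the level $L=M$, \eqref{eq:curvature} gives $b^2\lesssim J^2$. So \eqref{eq:fluxII} yields
\begin{equation}\label{eq:high}
\Phi_M(Yw')\lesssim1/J .
\end{equation}

\emph{The second cutoff.} On a tile with $d<r_0$ and nearest vertex $p$, write $x-p=tv+yv^\perp$ and put
\[
\rho=(y^2+t^2/M^2)^{1/2},\qquad q=\min\big(1,\max(0,\,2+J^{-1}\log_2\rho)\big).
\]
Put $q=1$ on all other tiles. The diagonal element $q$ vanishes where $d\le2^{-2J}$, and equals one where $d\ge M2^{-J}$. It is continuous across hinges and commutes with $\chi$. We have $|X\rho|\le1/M$, $|Y\rho|\le1$ and $|\partial_\theta\rho|\le M\rho$, and the area element is $2\pi M\rho\,d\rho$. Thus
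\begin{equation}\label{eq:q}
\|Xq\|_2^2\lesssim\frac1{JM},\qquad \|Yq\|_2^2\lesssim\frac MJ,\qquad \|Dq\|\lesssim M .
\end{equation}
Let $w=qw'q$. It is $2^{-2J}$-admissible, it tends to $K$ in $L^2(\Mcal)$, and $\|Xw\|_2^2\lesssim1/(JM)$.

Let $\mathfrak q$ be the operator $\yy\mapsto q\yy q$. From $G_\ell\mathfrak q=\mathfrak qG_\ell+G_\ell[D,\mathfrak q]G_\ell$ and \eqref{eq:q}, we get $\|G_\ell\mathfrak q\yy\|_2\lesssim\|G_\ell\yy\|_2$ for $\ell\ge M$. The Leibniz rule and \eqref{eq:high} now give
\[
\Phi_M(Yw)\lesssim\Phi_M(Yw')+\|Yq\|_2^2/M\lesssim1/J .
\]

\emph{The low level.} For $\eps=2^{-2J}$ and $L=J$, \eqref{eq:curvature} gives $b\lesssim1$. Apply \eqref{eq:fluxI} with $L'=M$. All three terms on its right side are $O(1/J)$, so $\|JG_JYw\|_2\lesssim1$. By \eqref{eq:resolvent} and $b\lesssim1$, it follows that
\[
\|Y(JG_Jw)\|_2\lesssim1
\]
uniformly in $J$. The connection depends on $J$, but $D-\partial_\theta$ is uniformly bounded. Hence the contractions $JG_J$ tend strongly to the identity, and $JG_Jw\to K$ in $L^2(\Mcal)$. The graph of $Y$ is weakly closed, which proves the proposition.
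\end{proof}

\subsection{Commutation with holonomy}
\begin{theorem}[rigidity]\label{thm:rigidity}
Let $\Omega$ be any convex polyhedron and let $K\in\Ncal$. For almost every $(x,v)$, the operator $K(x,v)$ commutes with the holonomy of every regular loop based at $x$.
\end{theorem}

\begin{proof}
We first show that $YK\in\ker X$. Fix $t$. By Proposition~\ref{prop:YK},
\[
z_s=s^{-1}(X_tY_sK-Y_sX_tK)\longrightarrow X_tYK-YK\qquad\text{in }L^2(\Mcal),\quad s\to0 .
\]
The two terms of $z_s$ are conjugate by the holonomy of a rectangle with sides $t$ and $s$. For almost every $(x,v)$ and each $P$, this holonomy fixes $\ee_P$ when $s$ is small. So there are diagonal projections $f_s$ with $\tau(f_s)\to1$ and $f_sz_sf_s=0$. The limit of $z_s$ is therefore zero.

Thus $Y$ is a derivation from $\Ncal$ into $L^2(\Ncal)=\ker X$. The unitary group of $\Ncal$ acts on the skew-adjoint elements of $L^2(\Ncal)$ by the affine isometries $\xi\mapsto u\xi u^*-(Yu)u^*$. The orbit of zero is bounded by Proposition~\ref{prop:YK}. Its circumcenter $\xi$ is a fixed point. Hence $YK=[K,\xi]$ for unitary $K$, and by linearity for all $K\in\Ncal$. Let $f\in\Ncal$ be the spectral projection $\one_{[0,n]}(|\xi|)$. On $f\Ncal f$ the derivation $Y$ is the commutator with the bounded element $f\xi$, so $Y_s$ preserves $f\Ncal f$. Letting $n\to\infty$ gives $Y_s\Ncal\subset\Ncal$.

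It follows that any composition of maps $X_t$ and $Y_s$ with total displacement zero fixes $K$. So, almost everywhere, $K(x,v)$ commutes with the holonomies of the countably many loops made of rational steps along $v$ and $v^\perp$. Every regular loop at $x$ is a uniform limit of such loops. By flatness, the holonomies converge strongly.
\end{proof}

\section{The holonomy of a generic polyhedron}\label{sec:generic}

In the first two subsections we assume (H1)--(H3). We consider only directions $v$ which are neither parallel nor perpendicular to a side. By Lemma~\ref{lem:S}, $\rr\ts\ne0$ at every hinge. Hence a nonzero solution of \eqref{eq:hinge} is nonzero on at least three of the four tiles.

\subsection{Holonomy about a vertex}
The tiles with a vertex at a given point $p$ are permuted among themselves by the hinges through $p$. Let $W_p$ be the holonomy on these tiles of a small loop winding once about $p$.

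\begin{lemma}\label{lem:vertex}
For almost every $v$, no $W_p$ has a nonzero fixed vector.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be a class of tiles connected by hinges through $p$. There are countably many such classes. Let $\mathcal F_\theta\subset\ell^2(\mathcal C)$ be the space of functions satisfying \eqref{eq:hinge} at all these hinges. Finitely many rays from $p$ meet every tile of $\mathcal C$, so a fixed vector extends by transport to an element of $\mathcal F_\theta$. We show that $\mathcal F_\theta=0$ almost everywhere.

First, $\mathcal F_\theta$ has no nonzero element $\xi$ of finite support. By (H2), there is a $\mathbb Q$-linear map $\psi:\R\to\R$ with $\psi(\pi)=0$ which vanishes at no face angle. Among the hinges through $p$ at which $\xi\ne0$, choose one whose polar angle $\varphi$ maximizes $\psi$. Three of its tiles carry nonzero values, and two of these are mirror images. Their other sides at $p$ have polar angles $\varphi\pm\omega$, where $\omega$ is a face angle. One of these has a larger value of $\psi$, a contradiction.

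We finish with the dimension argument of Delyon and Souillard \cite{DS}. The rotations about $p$ preserving $\mathcal C$ form a finitely generated abelian group $\Gamma_p$. It acts freely on $\mathcal C$ with finitely many orbits. Let $\mathcal C_n$ be the union of the translates of a fundamental domain over the $n$-th box in $\Gamma_p$. Suppose $\xi\in\mathcal F_\theta$ vanishes on the tiles of $\mathcal C_n$ which share a hinge with its complement. Then $\one_{\mathcal C_n}\xi$ is a finitely supported solution, hence zero. So the restrictions of $\mathcal F_\theta$ to $\mathcal C_n$ form a space of dimension $o(|\mathcal C_n|)$, uniformly in $\theta$. If $Q_\theta$ is the projection onto $\mathcal F_\theta$, then $\Tr(\one_{\mathcal C_n}Q_\theta)=o(|\mathcal C_n|)$. By rotation covariance, $\int(Q_\theta)_{PP}\,d\theta$ is constant on $\Gamma_p$-orbits. It must therefore vanish.
\end{proof}

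\subsection{Irreducibility}
\begin{proposition}\label{prop:irreducible}
For almost every $v$ and every $x$ on no side, an operator on $\Hcal_x$ which commutes with all holonomies is scalar.
\end{proposition}

\begin{proof}
Take $v$ as in Lemma~\ref{lem:vertex}. We may assume that the operator $K$ is self-adjoint. Transport extends it to all points on no side, independently of the path. The entry $K_{QP}$ is constant on $P\cap Q$, since transport inside this convex set fixes $\ee_P$ and $\ee_Q$. Call $Q$ a \emph{partner} of $P$ if their interiors meet and $K_{QP}\ne0$. This relation is symmetric. It has two properties.
\begin{enumerate}[label=(\roman*)]
\item If a side of a partner $Q$ passes through the interior of $P$, then one of the two tiles beyond that hinge is also a partner of $P$.
\item If $Q$ is a partner of $P$, then a vertex of either tile which lies in the closure of the other is a vertex of both.
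\end{enumerate}
Property (i) holds because $K\ee_P$ satisfies \eqref{eq:hinge} inside $P$. For (ii), let $p$ be a vertex of $P$ which lies in $\overline Q$ and is not a vertex of $Q$. A sufficiently small loop about $p$, based in $P\cap Q$, fixes $\ee_Q$. It therefore fixes $K\ee_Q$. The component of $K\ee_Q$ on the tiles with a vertex at $p$ is then fixed by $W_p$. By Lemma~\ref{lem:vertex}, $K_{PQ}=0$.

Let $[p,p']$ be a side of $P$, carrying the edge $e$. Let $Q$ be a partner with a vertex at $p$, whose angle at $p$ contains the directions just inside $P$ along this side. We claim that $Q$ also carries $e$ on $[p,p']$. Suppose first that $[p,p']$ enters the interior of $Q$, and follow it. By (ii) we meet no vertex of the current partner before $p'$, and by (i) we can continue across each hinge. On reaching $p'$ we are at a vertex, by (ii). This produces a generalized diagonal of length $|e|$ which is not an edge, contrary to (H3). So $Q$ has a side along $[p,p']$. By (ii) that side ends at $p'$, and by (H3) it carries $e$.

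Now let the angle of $P$ at $p$ be a least face angle of $\Omega$, bounded by the edges $e$ and $e'$. Suppose that $P$ has a partner other than itself. Move inside $P$ to the vertex $p$, and then around $p$ toward $e$, applying (i) at each of the finitely many hinges. Since $P$ has no side in its own interior, we reach a partner $Q\ne P$ of the kind considered in the claim. So $Q$ carries $e$ in the same place as $P$. Its angle at $p$ is at least that of $P$, so the claim also applies to $e'$. Two edges determine a face, and three noncollinear points determine its placement. Thus $Q=P$, a contradiction. We have shown that $\ee_P$ is an eigenvector of $K$ for every tile $P$ of this face.

Finally, suppose this holds for all tiles of a face $F$. Consider a hinge with tiles $P,Q$ on one side, where $P$ belongs to $F$. The eigenvector given by the mirror image of $P$ is transported to a combination of $\ee_P$ and $\ee_Q$ with both coefficients nonzero. It is not orthogonal to the eigenvector $\ee_P$, so it has the same eigenvalue. Hence all four tiles of the hinge give eigenvectors with one eigenvalue. Since $\Tcal$ is connected by hinges, $K$ is scalar.
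\end{proof}

\subsection{Genericity of the hypotheses}
\begin{proof}[Proof of Theorem~\ref{thm:generic}]
By the Legendre--Steinitz theorem, the convex polyhedra of one combinatorial type form a smooth manifold; see \cite{RSZ}. Projective maps close to the identity act on it. Failure of (H1)--(H3) means that one of countably many equations holds. Each equation prescribes an angle, or equates $|e|$ with the length of a generalized diagonal $\beta\ne e$ having a given itinerary. We show that each has nonzero differential wherever it causes such a failure. For an angle this is clear, because a suitable linear map changes it to first order.

Suppose $|\beta|=|e|$. The length of $\beta$ is stationary among broken lines with their corners on the prescribed edges. Its first variation under a projective vector field $\xi$ is therefore $\int_\beta\langle(\nabla\xi)\dot\beta,\dot\beta\rangle\,ds$. Suppose this always equals the variation of $|e|$, and let $\hat e$ be the direction of $e$. Linear fields give
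\[
\int_\beta\dot\beta\otimes\dot\beta\,ds=|e|\,\hat e\otimes\hat e .
\]
So $\beta$ lies on a line parallel to $e$. The fields $\xi(x)=(l\cdot x)x$, $l\in\R^3$, then give $(1+\hat e\otimes\hat e)(x_\beta-x_e)=0$, where $x_\beta$ and $x_e$ are the two barycenters. Thus $\beta$ lies on the line of $e$. By convexity $\beta=e$, a contradiction.

For a tetrahedron, each equation says that an algebraic function of the six edge lengths, defined over $\overline{\mathbb Q}$, vanishes. At an algebraically independent point this forces the function to vanish identically nearby, contrary to what was just proved.
\end{proof}

\section{The holonomy of the regular tetrahedron}\label{sec:tetra}

Let $\Omega$ be the regular tetrahedron. Then $\cos\alpha=1/3$, so $\gamma=\pi/\alpha$ is irrational. As in \cite[Section~10]{P}, all tiles lie on one triangular tessellation. Color its vertices $1,2,3$ so that each triangle has all three colors, and number the vertices of $\Omega$ from $1$ to $4$. A tile over a given triangle assigns distinct vertices to the three colors. This identifies $\Hcal_x$ with the group algebra $\mathbb C[\mathfrak S_4]$. Crossing a side opposite the color $c$ applies $\rr+\ts s_c$, where $s_c$ is right multiplication by the transposition $(c\ 4)$.

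Let $n_1,n_2,n_3$ be unit normals to the three families of lines. Put $p_j=v\cdot n_j$, and let $f_j$ be the corresponding value of $\ts/\rr$. Let $\mathcal L$ be the algebra of left multiplications. Let $\xi_+$ and $\xi_-$ be unit vectors spanning the trivial and the sign representation.

\subsection{The commutant}
\begin{lemma}\label{lem:commutant}
For almost every $v$, the commutant of the holonomies is spanned by $\mathcal L$ and the two operators $|\xi_\pm\rangle\langle\xi_\mp|$.
\end{lemma}

\begin{proof}
The right multiplications form an algebra with blocks of sizes $1,1,2,3,3$. On $\xi_\pm$ each crossing acts by the scalar $R_\pm$. A loop has net crossing number zero with every line, so all holonomies fix both $\xi_\pm$. They therefore lie in a subalgebra of dimension $23$, whose commutant is the stated one. It suffices to show that the holonomies $W_1,W_2,W_3$ about the three vertices of the triangle containing $x$ generate an algebra of dimension at least $23$.

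These holonomies are rational functions of $(f_1,f_2,f_3)$. By \eqref{eq:ratio}, $f_j$ is a fixed nonconstant M\"obius function of $((1-p_j)/(1+p_j))^\gamma$. Analytic continuation in $\theta$ around the direction $n_j$ multiplies this power by $e^{4\pi i\gamma}$, which has infinite order, and leaves the other two unchanged. So the $f_j$ satisfy no polynomial relation on any interval. A nonzero rational function of them is thus nonzero for almost every $v$. It is enough to find one value of $(f_1,f_2,f_3)$ with the required dimension.

Take $(f_1,f_2,f_3)=(\eps,0,0)$. Opposite rays from a vertex of color $c$ have the types $s_a$ and $s_b$, where $\{a,b,c\}=\{1,2,3\}$. Hence $(W_c-1)/\eps\to\pm(s_a-s_b)$ as $\eps\to0$. By semicontinuity of rank, it remains to examine the unital algebra generated by the differences $s_a-s_b$.

In the two-dimensional representation, the $s_c$ are three distinct reflections, and their differences generate all matrices. In the standard three-dimensional representation, $1-(s_a-s_b)^2/3$ is the projection onto the line fixed by the stabilizer of $c$. The three lines span the space and are pairwise nonorthogonal, so the algebra acts irreducibly. The same holds for the twist of this representation by the sign. The two actions are inequivalent, because the trace of $(s_1-s_2)^2(s_2-s_3)$ is $-4$ in the first and $4$ in the second. We have found inequivalent irreducible actions of dimensions $1,2,3,3$. The algebra therefore has dimension at least $1+4+9+9=23$.
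\end{proof}

\subsection{Conserved quantities}
\begin{proposition}\label{prop:tetra}
For the regular tetrahedron and $K\in\Ncal$, the diagonal entry $K(x,v)_{PP}$ depends only on $v$.
\end{proposition}

\begin{proof}
We may assume $K=K^*$. By Theorem~\ref{thm:rigidity} and Lemma~\ref{lem:commutant},
\[
K=K_0+k|\xi_+\rangle\langle\xi_-|+\overline k|\xi_-\rangle\langle\xi_+|,\qquad K_0(x,v)\in\mathcal L .
\]
Both $K_0$ and $k$ are periodic in $x$ under the lattice of color-preserving translations. Transport commutes with $\mathcal L$, so $K_0$ is constant along lines of direction $v$. For almost every $v$ the linear flow on the torus is ergodic, and then $K_0$ is independent of $x$. An element of $\mathcal L$ has constant diagonal. It remains to show that $k=0$.

When a line of direction $v$ crosses the $j$-th family toward $n_j$, the function $k$ is multiplied by
\[
R_+/R_-=e^{i\phi_j},\qquad \phi_j=2\arctan(f_j/i).
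\]
Normalize the spacing of the lines to one, so that the $j$-th family is $\{n_j\cdot x\in\mathbb Z\}$. Then $k\exp\big(i\sum_j\phi_j\{n_j\cdot x\}\big)$, with braces denoting the fractional part, is an eigenfunction of the linear flow with frequency $\sum_j\phi_jp_j$. If it is nonzero, then $\sum_j\phi_jp_j=l\cdot v$ for some $l$ in the dual lattice.

Suppose that this holds for a set of directions of positive measure. By analyticity it holds, with one $l$, on a whole interval between consecutive normal directions. At an endpoint $\theta_0$ of that interval, two of the $\phi_j$ are analytic. The third has $p_j=\pm1$ and the form $C+C'|\theta-\theta_0|^{2\gamma}(1+o(1))$ with $C'\ne0$. Since $2\gamma$ is not an integer, the identity is impossible.
\end{proof}

\section{The equidistribution theorems}\label{sec:final}

\subsection{Global assembly}
\begin{proof}[Proof of Theorem~\ref{thm:QE}]
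It suffices to treat self-adjoint observables. By Theorem~\ref{thm:rigidity} and Proposition~\ref{prop:irreducible}, $K_a(x,v)$ is a scalar function on $\R^2\times S^1$. It is invariant under $\Gamma$. The product of the reflections in two adjacent sides of a tile belongs to $\Gamma$. By (H2), $\Gamma$ thus contains irrational rotations about two different points, and is dense in the group of orientation-preserving isometries. This group acts transitively on $\R^2\times S^1$, so $K_a$ is the constant $\tau(a)$. Proposition~\ref{prop:variance} gives \eqref{eq:QE}.

Apply \eqref{eq:QE} to a countable uniformly dense family of smooth functions compactly supported in the open faces. Chebyshev's inequality and a diagonal argument give one subsequence of density one along which \eqref{eq:equi} holds for all of them. Both sides of \eqref{eq:equi} are given by probability measures, so no mass is lost at the edges. Hence \eqref{eq:equi} holds for every continuous $f$.
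\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tetra}]
Let $a$ be a real smooth function of position, compactly supported in the open faces. Compute $\tau$ over a period cell of the tessellation. For each fixed $v$, the average of $a$ over this cell and all its tiles is $\tau(a)$. Proposition~\ref{prop:tetra} therefore gives
\[
\|K_a\|_2^2=\tau(K_aa)=\tau(K_a)\tau(a)=\tau(a)^2 .
\]
Thus $K_a=\tau(a)$, and Proposition~\ref{prop:variance} gives \eqref{eq:QE} for multiplication by $a$. The subsequence is extracted as before.
\end{proof}

\subsection{Relation to earlier work and analytic dependencies}\label{subsec:relation}
The averaging argument of Section~\ref{sec:variance} goes back to Shnirelman, Zelditch and Colin de Verdi\`ere \cite{Sh,Z,CdV}. Jakobson, Safarov and Strohmaier \cite{JSS} extended it to ray-splitting systems, under an ergodicity hypothesis on an associated transfer dynamics. In our setting the required ergodicity is proved, with the interference between recombining branches retained. Theorem~\ref{thm:tetra} is a Steklov counterpart of the theorem of Marklof and Rudnick on rational polygons \cite{MR}.

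The solution in Lemma~\ref{lem:wedge} is of classical type \cite{Ma}. As $\kappa\to\infty$, the matrix $S$ tends to the planar corner matrix of \cite{LPPS,GMW}, where the angles $\pi/m$ already play a special role. A general scattering theory for Dirichlet-to-Neumann maps with mass is developed in \cite{GMW}. We use the explicit formula because we need control at glancing and normal incidence, and the exact zeros of $\rr$ and $\ts$.

The identity behind Section~\ref{sec:flux} is a form of the Guillemin--Kazhdan energy identity \cite{GK}, developed for flat cone surfaces by Forni and Moll \cite{FM}. OpenAI \cite{O} used it to prove that bounded invariant functions of a triangular billiard are transversally constant. We take from \cite{O} this strategy and the cutoff along flights of length $\eta/\eps$. That proof treats scalar functions and uses an exact recurrence between angular modes, which fails when $S$ depends on the direction. The connection of Lemma~\ref{lem:gauge}, the two-level argument of Proposition~\ref{prop:YK}, the passage to holonomy, and the computations of Sections~\ref{sec:generic} and~\ref{sec:tetra} are the new steps.

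The external results used in the proofs are the Weyl law \eqref{eq:weyl}, Dirichlet $H^2$ regularity on convex domains, the Legendre--Steinitz theorem, and basic facts about finite von Neumann algebras. No theorem of \cite{O} or \cite{P} is assumed. We obtain no rate in \eqref{eq:QE}, and we do not exclude exceptional subsequences of density zero. Apart from the regular tetrahedron, we do not decide equidistribution for polyhedra violating (H1)--(H3); Proposition~\ref{prop:variance} and Theorem~\ref{thm:rigidity} still apply to them.

\end{document}
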